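\documentclass{article}

\usepackage{amsmath,amssymb}
\usepackage{algorithmic}
\usepackage{algorithm}

\newcommand{\X}{{\cal X}}
\newcommand{\J}{{\cal J}}
\newcommand{\C}{{\cal C}}
\newcommand{\inn}{\mathop{\rm in}}
\newcommand{\out}{\mathop{\rm out}}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{question}{Question}

\newcommand{\qed}{\hfill \rule{1ex}{1ex}}
\newenvironment{proof}{\noindent{\bf Proof}: }{\qed\medskip}

\title{Sorting with Three Stacks in Parallel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the permutations which can be sorted by three stacks in
parallel can be recognised, and sorted, in polynomial time.
Equivalently, there are polynomial time algorithms for 3-colouring
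circle graphs and for three-page book embedding with a fixed vertex
order. The result persists when any fixed number of queues is added.
So, unless ${\rm P}={\rm NP}$, sorting with $s$ stacks and $q$ queues
in parallel is tractable exactly when $s\le 3$. We also treat a deque
in parallel with a stack, and show how to count the 3-colourings of a
circle graph in polynomial time.
\end{abstract}

\section{Introduction}

Ever since Knuth \cite{Knu} determined which permutations can be sorted
by a stack, three questions have been asked of each new sorting device.
How should it be operated? Which inputs defeat it? How many inputs can
it sort? Albert and Atkinson \cite{AA} considered all three for the
fork stack, in which several items may be moved at once, and a recent
collection of problems in the area is \cite{Vat}. The algorithm of
\cite{AA}, like Knuth's, succeeds because the operator never faces a
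real choice: at each stage there is an easily recognised move which is
at least as good as any other.

Real choices appear once several working stacks stand side by side, so
that each incoming item must be assigned to one of them. Parallel
arrangements of stacks and of queues were studied by Even and Itai
\cite{EI} in 1971, and soon afterwards by Tarjan \cite{Tar} and Pratt
\cite{Pra}. Queues alone can be operated greedily. Sorting with $s$
stacks amounts to $s$-colouring a {\em circle graph}, the intersection
graph of a set of chords of a circle. For two stacks, and for a single
deque, there are linear time algorithms \cite{RT}, and for two stacks
even the enumeration problem has been solved \cite{ABM}. On the other
hand, the colouring problem is NP-complete when $s$ is part of the
input \cite{GJMP}, and indeed for each fixed $s\ge4$ \cite{Ung1}.

That leaves three stacks. A polynomial time algorithm was announced by
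Unger \cite{Ung2}, but Eppstein \cite{Epp} pointed out that essential
details were missing, and Bachmann, Rutter and Stumpf \cite{BRS} gave
counterexamples to the method. The problem is also well known in graph
drawing, where it asks whether a graph with a prescribed vertex order
can be embedded in a book with three pages \cite{DW}. The best previous
result known to us is due to Ajaykrishnan, Ganian, Lokshtanov and
Surianarayanan \cite{AGLS}, whose algorithm runs in time
$n^{O(\log n)}$.

In this paper we solve the problem in polynomial time. The algorithm
applies to three stacks together with any fixed number of queues, and
to a stack together with a deque (Theorem \ref{MAIN}). This determines
the complexity of sorting for every parallel arrangement of stacks and
queues (Theorem \ref{DICH}). For three stacks we can even count the
successful assignments of items to stacks in polynomial time (Theorem
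\ref{COUNT}). The exponents are in the thousands, so the algorithms are
not practical.

We take one idea from \cite{AGLS}. By repeated halving, a 3-coloured
set of chords can be cut in two in such a way that there are only
polynomially many candidates for the colours of the severed chords.
Used recursively, this gives a quasi-polynomial bound, because a
subproblem depends on the outcome of all the cuts which led to it. Our
main contribution is to show that the cuts can be steered so that each
subproblem is affected by only boundedly many of its predecessors, and
that the effect of each can be described without reference to the
others. There are then only polynomially many subproblems altogether.

As an example, here is a way of sorting $352614$ with three stacks. The
top of each stack is on the left.
\[
\begin{array}{r|r|r|r|l}
\mbox{Input} & \mbox{First} & \mbox{Second} & \mbox{Third} &
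\mbox{Output} \\ \hline
352614 & & & & \\
2614 & 3 & 5 & & \\
614 & 23 & 5 & & \\
14 & 23 & 5 & 6 & \\
4 & 123 & 5 & 6 & \\
4 & & 5 & 6 & 123 \\
 & 4 & 5 & 6 & 123 \\
 & & & & 123456
\end{array}
\]
The item 2 could have been placed on any of the stacks. In a long input
the consequences of such a choice may not be felt until much later. The
permutation $23451$ cannot be sorted at all, since its first four items
must be stored simultaneously and no two of them can share a stack.

\section{Definitions and formalities}

A {\em network} consists of $s$ stacks, $q$ queues and $d$ deques, which
we call its {\em devices}. The network is fixed, and running times are
measured in terms of the length $n$ of the input permutation. A move
transfers either the next input item to a device, or an item from a
device to the output. The input is {\em sortable} if some sequence of
moves outputs $1,2,\ldots,n$ in that order.

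We regard every device as having two ends, a head and a tail. In a
stack, items enter and leave at the head. In a queue they enter at the
head and leave at the tail. In a deque either end may be used for
either purpose. A {\em label} specifies a device, together with a
permitted choice of entry end and exit end. If the two ends are the
same we call the label a {\em colour}, and otherwise a {\em through
label}. There are $s+2d$ colours.

A {\em diagram} is a set of disjoint pairs $(a,b)$, $a<b$, of points of
$[N]=\{1,\ldots,N\}$. These pairs are its {\em chords}. If $a<a'<b<b'$
then $(a,b)$ and $(a',b')$ {\em cross}. If $a<a'<b'<b$ they are {\em
nested}, and $(a',b')$ is {\em inside} $(a,b)$. When each chord $e$ has
been given a label, we write $\inn(e)$ and $\out(e)$ for the entry and
exit ends which that label specifies.

\begin{definition}
A labelling of a set of chords is {\em valid} if the following hold
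whenever $e$ and $e'$ are assigned to the same device and $e$ begins
before $e'$:
\begin{itemize}
\item[(V1)] if $e$ and $e'$ cross, then $\out(e)\ne\inn(e')$;
\item[(V2)] if $e'$ is inside $e$, then $\out(e')=\inn(e')$.
\end{itemize}
\end{definition}

In a valid labelling, chords of the same colour do not cross. If all
the devices are stacks this is the only condition, and we speak of a
{\em proper colouring}.

Call a sequence of moves {\em eager} if it never makes an input move
while the item due next in the output is in storage. In an eager
sorting of $\pi$, the times at which each item enters and leaves
storage are determined by $\pi$ alone. These pairs of times are defined
whether or not $\pi$ is sortable, and form the {\em diagram of $\pi$}.
The following observation goes back in essence to \cite{EI} and
\cite{Pra}.

\begin{proposition}
\label{LABEL}
A permutation is sortable if and only if its diagram has a valid
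labelling.
\end{proposition}

\begin{proof}
Suppose that at some moment of a successful sorting the item due next
is in storage. Only input moves occur before it leaves, so it is
already at the end by which it will leave, and we may remove it at
once. Thus a sortable permutation can be sorted eagerly.

A labelling of the diagram prescribes an eager sequence of moves, and
we need only ask whether these moves are possible. When two items are
together in a device, the later arrival is the nearer of the two to the
end by which it entered. An item can leave precisely when it is nearer
to its exit end than every other item in its device. For two crossing
chords the earlier arrival leaves first, and this requirement is (V1).
For two nested chords the later arrival leaves first, and it is (V2).
\end{proof}

From now on we work with an arbitrary diagram having $n$ chords. By
deleting or adding unused points we arrange that $N=2^\ell$, where
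$\ell\ge2$ and $N=O(n)$. An {\em interval} is a non-empty set of
consecutive integers in $[N]$. Intervals do not wrap around, but we
will also refer to the cyclic order on $[N]$.

For disjoint sets of points $A$ and $B$, let $E(A,B)$ be the set of
chords joining $A$ to $B$. A {\em region} is a union of one, two or
three intervals. For a region $R$, let $E[R]$ be the set of chords with
at least one end in $R$, and $\partial R$ the set of those with exactly
one. The chords with both ends in $R$ are {\em internal} to $R$.

\section{Cutting a coloured diagram}
\label{CUTSEC}

Throughout this section we fix a diagram and a proper colouring of it
with at most three colours. We will divide $[N]$ recursively into
regions $R$, in a way which depends on the colouring, so that the
colours on each $\partial R$ have a short description. The argument has
three steps:
\begin{itemize}
\item
We define {\em plain} pairs of intervals. The colours of the chords
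joining such a pair can be described with $O(\log n)$ bits.
\item
We show that any four intervals can be shared out between two regions
so that all the pairs which are separated are plain.
\item
We show that the four intervals can be chosen so that boundedly many
plain pairs always account for all the chords leaving a region.
\end{itemize}

Call a pair $(A,B)$ of disjoint sets of points {\em uniform} if at most
one colour occurs on $E(A,B)$. The next lemma is where the argument
would fail for four colours.

\begin{lemma}
\label{CROSS}
If $A$, $B$, $C$, $D$ lie in four disjoint arcs which occur in that
cyclic order, then at least one of $(A,C)$ and $(B,D)$ is uniform.
\end{lemma}

\begin{proof}
Every chord of $E(A,C)$ crosses every chord of $E(B,D)$, so the two
sets have no colour in common. They cannot both use two colours.
\end{proof}

The {\em dyadic} intervals are $[N]$, its two halves, their halves, and
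so on down to single points. Any two of them are disjoint, or else one
contains the other.

\begin{definition}
The {\em cells} of an interval $I$ are its first point, its last point,
and the maximal dyadic intervals contained in the rest of $I$. A pair
$(I,J)$ of disjoint intervals is {\em plain} if $(D,D')$ is uniform for
every cell $D$ of $I$ and every cell $D'$ of $J$.
\end{definition}

\begin{lemma}
\label{CELLS}
The cells of an interval $I$ partition it, and there are at most
$2\ell$ of them. Each cell of a subinterval of $I$ is contained in a
cell of $I$. Consequently a plain pair remains plain when its members
are replaced by subintervals.
\end{lemma}

\begin{proof}
Let $I^\circ$ be $I$ without its end points. Its maximal dyadic
subintervals partition it. They contain neither $1$ nor $N$, so their
lengths are among $1,2,4,\ldots,2^{\ell-2}$. There cannot be three of
the same length, since the dyadic interval of twice that length
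containing the middle one would lie in $I^\circ$. So there are at most
$2(\ell-1)+2$ cells. If $K\subseteq I$ is an interval then
$K^\circ\subseteq I^\circ$, and the remaining assertions follow.
\end{proof}

The next lemma adapts the halving argument of \cite{AGLS}. We always
halve along the same dyadic grid, so that the conclusion is a property
of the resulting intervals and does not refer to the way they were
found.

\begin{lemma}
\label{CUT}
Let $X_1,X_2,X_3,X_4$ be disjoint intervals, listed from left to right.
There are non-empty families of intervals $\X_1$ and $\X_2$, which
together partition $X_1\cup X_2\cup X_3\cup X_4$, such that:
\begin{itemize}
\item
each family has at most three members, and these are subintervals of
different $X_i$;
\item
$(I,J)$ is plain for all $I\in\X_1$ and $J\in\X_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(W,X,Y,Z)$ be $(X_1,X_2,X_3,X_4)$ if $(X_1,X_3)$ is uniform, and
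$(X_2,X_3,X_4,X_1)$ otherwise. By Lemma \ref{CROSS}, $(W,Y)$ is
uniform. We grow two sets, beginning with $A=W$ and $B=Y$, by adding to
them the points of $X$ and $Z$ in {\em batches}. We regard $W$ and $Y$
as the first two batches.

We distribute $X$ first. At each stage its undistributed part is
$X\cap\Delta$ for a dyadic interval $\Delta$, initially $[N]$. The
points of $X$ to the left of $\Delta$ are in $A$, and those to the
right are in $B$. If $\Delta$ is not a single point, let $\Delta_1$ and
$\Delta_2$ be its left and right halves, and put $U_i=X\cap\Delta_i$.
The sets $A,U_1,U_2,B$ occur in that cyclic order.
\begin{itemize}
\item
If $(A,U_2)$ is uniform, add the batch $U_2$ to $B$ and replace
$\Delta$ by $\Delta_1$.
\item
Otherwise $(U_1,B)$ is uniform, by Lemma \ref{CROSS}. Add the batch
$U_1$ to $A$ and replace $\Delta$ by $\Delta_2$.
\end{itemize}
When $\Delta$ has become a single point $p$, add the batch
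$X\cap\{p\}$ to $A$. At most one chord has an end in this batch. Now
$B,Z,A$ occur in that cyclic order, and we distribute $Z$ in the same
way with the roles of $A$ and $B$ exchanged.

Let $\X_1$ consist of the non-empty sets among $W$, $X\cap A$ and
$Z\cap A$, and $\X_2$ of the non-empty sets among $Y$, $X\cap B$ and
$Z\cap B$. These are intervals, and the first condition holds.

Every cell of one of these intervals lies in a single batch. This is
clear for $W$ and $Y$, and for cells which are single points. If the
point $p$ belongs to $X$ then it is the last point of $X\cap A$. So any
other cell of $X\cap A$ or $X\cap B$ is a dyadic interval not
containing $p$. It therefore lies in one of the halves discarded on the
way from $[N]$ to $p$, and hence in one batch. The same applies to $Z$.

Finally, a batch in $A$ and a batch in $B$ always form a uniform pair.
This is true of $W$ and $Y$. In any other case, the later of the two
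batches formed a uniform pair with the whole of the opposite set at the
time it was added, and that set already contained the earlier batch.
The second condition follows.
\end{proof}

We now need a way to record what a region has inherited from earlier
cuts.

\begin{definition}
A {\em frame} is a pair $(\X,\J)$ of families of intervals, all
disjoint from one another, with the following properties. The family
$\X$ has one, two or three members, and their union $R$ is the {\em
region} of the frame. Every chord of $\partial R$ has an end in a
member of $\J$, and every member of $\J$ contains an end of such a
chord.

The {\em degree} $\deg X$ of an interval $X\subseteq R$ is the number
of pairs $(J,c)$ such that $J\in\J$ and some chord of colour $c$ joins
$X$ to $J$.

The frame is {\em good} if $(X,J)$ is plain for all $X\in\X$ and
$J\in\J$, and the degrees of the members of $\X$, taken in decreasing
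order, are at most $57$, $48$ and $39$ respectively.
\end{definition}

Whether a frame is good depends only on the colours of the chords of
$\partial R$. In a good frame the degrees sum to at most $144$, and in
particular $|\J|\le144$. Each cut will raise the degrees a little. The
following lemma allows us to bring them down again.

\begin{lemma}
\label{HALVE}
Let $X$ be an interval in the region of a frame, with at least two
points and with degree at most $57$. Then $X$ can be split into two
intervals, each of degree at most $30$.
\end{lemma}

\begin{proof}
Consider any splitting of $X$ into a left part $X'$ and a right part
$X''$. For each colour $c$, at most one member of $\J$ is joined by
chords of colour $c$ to both $X'$ and $X''$. For suppose that there
were two, named so that $X',X'',J',J''$ occur in that cyclic order. A
chord of colour $c$ from $X'$ to $J'$ would then cross one from $X''$
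to $J''$. Hence
\[
\deg X'+\deg X''\le\deg X+3\le60.
\]
If $\deg X\le30$, let $X'$ be the first point of $X$. Otherwise let
$X'$ be the shortest initial segment of degree $30$. This exists
because adding a point raises the degree by at most one. It is not the
whole of $X$, and $\deg X''\le30$.
\end{proof}

\begin{proposition}
\label{SPLIT}
Let $(\X,\J)$ be a good frame whose region $R$ has at least four
points. Then there are good frames $(\X_1,\J_1)$ and $(\X_2,\J_2)$
whose regions partition $R$, such that every member of $\X_1\cup\X_2$
is contained in a member of $\X$.
\end{proposition}

\begin{proof}
We first refine $\X$ to four intervals. So long as there are fewer than
four, choose one of largest degree among those with at least two
points, taking the leftmost in case of a tie, and split it by Lemma
\ref{HALVE}. Every interval created in this way has degree at most
$30$. If any member of $\X$ has degree greater than $30$, then a member
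of largest degree is the first to be split. So the degrees of the four
resulting intervals, in decreasing order, are at most
\[
48,\ 39,\ 30,\ 30.
\]

Now apply Lemma \ref{CUT} to these four intervals, obtaining families
$\X_1$ and $\X_2$ with unions $R_1$ and $R_2$. Let $\J_1$ consist of
those members of $\J\cup\X_2$ which are joined to $R_1$ by a chord, and
define $\J_2$ symmetrically. Then $(\X_1,\J_1)$ is a frame. For
$X\in\X_1$ and $J\in\J_1$ the pair $(X,J)$ is plain, by Lemma
\ref{CELLS} if $J\in\J$, and by Lemma \ref{CUT} if $J\in\X_2$.

The members of $\X_1$ are contained in different ones of the four
intervals. So their degrees in the old frame, in decreasing order, are
at most $48$, $39$ and $30$. In the new frame a degree can be larger by
at most $9$, since there are three colours and at most three members of
$\X_2$. Thus $(\X_1,\J_1)$ is good, and similarly so is $(\X_2,\J_2)$.
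\end{proof}

The frame $(\{[N]\},\emptyset)$ is good, so repeated application of
this proposition gives:

\begin{theorem}
\label{TREE}
For every proper colouring of a diagram with at most three colours
there is a binary tree of good frames with the following properties.
The region of the root is $[N]$, the region of each leaf has at most
three points, and the region of every other node is partitioned by the
regions of its two children.
\end{theorem}

\section{The sorting algorithm}

Call a network {\em small} if it consists either of at most three
stacks and any number of queues, or of one deque and at most one stack.
Throughout this section the network is small, so there are at most
three colours.

We cannot construct the tree of Theorem \ref{TREE} without already
knowing a solution. Instead we will examine every region $R$, using a
catalogue of labellings of $\partial R$ which includes all those that
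the tree might require. We begin with the part of the catalogue which
concerns through labels. A reader interested only in stacks may skip
the next lemma.

\begin{lemma}
\label{THROUGH}
In polynomial time one can compute, for each pair $I,J$ of disjoint
intervals, a list $L(I,J)$ of partial labellings of $E(I,J)$ with the
following property. If the diagram has a valid labelling, then it has
one whose through labels on $E(I,J)$ form a member of $L(I,J)$ for
every $I$ and $J$.
\end{lemma}

\begin{proof}
Let $I$ lie to the left of $J$, and put $r=q+d$. Call
$Q\subseteq E(I,J)$ a {\em candidate} if $Q$ does not contain $r+1$
pairwise nested chords, and $E(I,J)\setminus Q$ does not contain four
pairwise crossing chords. In any valid labelling, the chords of
$E(I,J)$ which have through labels form a candidate. Indeed, by (V2)
nested chords with through labels occupy different devices, and
crossing chords cannot have the same colour.

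We bound the number of candidates by the sparse--dense argument of
\cite{FHKM}. List the chords of $E(I,J)$ in order of their left ends.
Increasing sequences of right ends then correspond to pairwise crossing
chords, and decreasing sequences to pairwise nested ones. If $Q$ and
$Q'$ are candidates, the Erd\H{o}s--Szekeres theorem gives
$|Q\setminus Q'|\le3r$. So any two candidates differ in at most $6r$
chords, and there are at most $(n+1)^{6r}$ of them. The same bound
holds with any subset of $E(I,J)$ in place of $E(I,J)$, and a candidate
restricts to a candidate on such a subset. We can therefore list all
the candidates in polynomial time by introducing the chords one by one.

It remains to say which through label each chord of $Q$ receives. If
the network has a deque, there are just two through labels. Chords
bearing different ones can neither cross, by (V1), nor be nested, by
(V2). So all the chords of $Q$ receive the same label, and we list both
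possibilities.

Now suppose that there is no deque, and take any valid labelling.
Define the {\em depth} of a chord $e$ assigned to a queue to be the
greatest size of a nested family of such chords whose outermost member
is $e$. Depths are at most $q$, and chords of equal depth are not
nested. So the labelling remains valid if we move every chord of depth
$j$ to the $j$th queue. We use this modified labelling.

For $x\in I$ let $a(x)$ be the greatest depth of a queue chord lying
strictly between $x$ and $\min J$. For $y\in J$ let $b(y)$ be the
greatest depth of one lying strictly between $\max I$ and $y$. Take
these to be $0$ if there is no such chord. Every chord inside $(x,y)$
lies in one of these two ranges or belongs to $E(I,J)$. So the depth of
$(x,y)\in Q$ is one more than the maximum of $a(x)$, $b(y)$ and the
depths of the chords of $Q$ inside it. Hence the labels on $Q$ can be
computed from $Q$, $a$ and $b$. The functions $a$ and $b$ are monotone
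with values in $\{0,\ldots,q\}$, so there are at most $(N+1)^{2q}$
possibilities for them, and we list the result of each.
\end{proof}

Next we deal with colours. A {\em staircase} on disjoint intervals $I$
and $J$ is a set of pairs $(D,D')$, where $D$ is a cell of $I$ and $D'$
a cell of $J$, in which no pair is strictly to the left of another in
both coordinates. A chord {\em belongs} to the staircase if it joins
the two cells of one of its pairs. The pairs of cells form a grid with
at most $2\ell$ rows and $2\ell$ columns, and a staircase is a subset
of a monotone lattice path between two opposite corners of this grid.
There are at most $2^{4\ell}$ such paths, each with at most $2^{4\ell}$
subsets. Allowing for the choice of $I$ and $J$, there are at most
$N^{12}$ staircases in all.

The {\em catalogue} $\C(R)$ of a region $R$ consists of all labellings
of $\partial R$ which can be produced as follows.
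\begin{itemize}
\item
For each maximal interval $I$ of $R$, and each maximal interval $J$ of
its complement, choose a member of $L(I,J)$. There are at most twelve
such pairs. This assigns through labels to some of the chords.
\item
Choose at most $144$ staircases, and a colour for each. Give every
remaining chord of $\partial R$ the colour of the first chosen
staircase to which it belongs. If some chord is left unlabelled,
discard the choice.
\end{itemize}
There are $O(N^6)$ regions, and all their catalogues can be computed in
polynomial time.

\begin{lemma}
\label{CAT}
Let $f$ be a valid labelling as in Lemma \ref{THROUGH}. If $R$ is the
region of a good frame in the diagram formed by the chords which $f$
colours, then the restriction of $f$ to $\partial R$ belongs to
$\C(R)$.
\end{lemma}

\begin{proof}
The through labels are supplied by Lemma \ref{THROUGH}. Let the frame
be $(\X,\J)$. There are at most $144$ triples $(X,J,c)$ such that a
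chord of colour $c$ joins $X\in\X$ to $J\in\J$. For each such triple,
take the pairs consisting of a cell of $X$ and a cell of $J$ which are
joined by a chord of colour $c$. These form a staircase, because chords
of colour $c$ do not cross. As $(X,J)$ is plain, every coloured chord
belonging to this staircase has colour $c$. Every coloured chord of
$\partial R$ belongs to one of these staircases, so they reproduce the
colours of $f$.
\end{proof}

The labels on $\partial R$ do not quite insulate a region from the rest
of the diagram, since a chord with no end in $R$ may pass between its
intervals. A bounded amount of extra information takes care of this.

\begin{definition}
The {\em signature} of a labelling of $E[R]$ consists of its
restriction to $\partial R$, together with the set of triples
$(I,I',\lambda)$ such that $I$ and $I'$ are maximal intervals of $R$,
possibly equal, and some internal chord labelled $\lambda$ has its left
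end in $I$ and its right end in $I'$.
\end{definition}

\begin{lemma}
\label{SWAP}
Let $f$ be a valid labelling of the whole diagram, and let $g$ be a
valid labelling of $E[R]$ with the same signature as $f$ has there. The
labelling which equals $g$ on $E[R]$ and $f$ elsewhere is valid.
\end{lemma}

\begin{proof}
Validity is a condition on pairs of chords, depending only on their
labels and the relative order of their ends. A pair within $E[R]$ is
labelled as in $g$. A pair with no member internal to $R$ is labelled
as in $f$. In any other pair, one chord $e$ is internal and the other
chord $e'$ has no end in $R$. There is an internal chord $e''$ with
$f(e'')=g(e)$ whose ends lie in the same maximal intervals as those of
$e$. The ends of $e$ and of $e''$ are in the same order relative to
those of $e'$. So the condition for $e$ and $e'$ follows from the
validity of $f$.
\end{proof}

Algorithm \ref{ALG} keeps, for each region $R$, a table $T(R)$ of valid
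labellings of $E[R]$, no two of which have the same signature. All the
tables are initially empty. To {\em offer} a labelling $g$ to $T(R)$ is
to add it provided that it is valid, that its restriction to
$\partial R$ is in $\C(R)$, and that its signature is not yet
represented.

\begin{algorithm}
\caption{Sorting with a small network}
\label{ALG}
\begin{algorithmic}
\FOR{each region $R$, in order of increasing size}
\IF{$R$ has at most three points}
\STATE Offer every labelling of $E[R]$ to $T(R)$.
\ELSE
\FOR{each partition of $R$ into regions $R_1$ and $R_2$}
\STATE Offer $g_1\cup g_2$ to $T(R)$, for all $g_1\in T(R_1)$ and
$g_2\in T(R_2)$ which agree on $E(R_1,R_2)$.
\ENDFOR
\ENDIF
\ENDFOR
\STATE Return a member of $T([N])$, or report failure if there is none.
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{MAIN}
For every small network there is a polynomial time algorithm which
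decides whether a permutation is sortable, and sorts it if it is. In
particular this holds for three stacks in parallel.
\end{theorem}

\begin{proof}
By Proposition \ref{LABEL} it is enough to show that Algorithm
\ref{ALG} runs in polynomial time and finds a valid labelling whenever
there is one. The size of $T(R)$ is at most a constant multiple of
$|\C(R)|$, and there are polynomially many pairs of regions, so the
running time is polynomial. Any labelling returned is valid by
construction.

Suppose that a valid labelling exists, and choose one, $f$, as in Lemma
\ref{THROUGH}. Apply Theorem \ref{TREE} to the chords which $f$
colours. We claim that, for each region $R$ of the resulting tree,
$T(R)$ contains a labelling with the same signature as $f$ has on
$E[R]$. By Lemma \ref{CAT}, it suffices to show that some valid
labelling with this signature is offered. At a leaf, the restriction of
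$f$ itself is offered.

Let $R$ have children $R_1$ and $R_2$, and by induction take
$g_1\in T(R_1)$ and $g_2\in T(R_2)$ with the signatures of $f$. They
both agree with $f$ on $E(R_1,R_2)$, so $g_1\cup g_2$ is offered. By
Lemma \ref{SWAP} we may overwrite $f$ with $g_1$ and retain validity.
This changes nothing on $E[R_2]$, so we may then overwrite the result
with $g_2$. Hence $g_1\cup g_2$ is valid.

It agrees with $f$ on $\partial R_1\cup\partial R_2$, which is the
union of $\partial R$ and $E(R_1,R_2)$. Every other chord of $E[R]$ is
internal to $R_1$ or $R_2$. Since each maximal interval of $R_i$ lies
in a maximal interval of $R$, the triples contributed by these chords
are determined by the signatures of $g_1$ and $g_2$. So $g_1\cup g_2$
has the required signature, and the claim is proved. At the root it
says that $T([N])$ is not empty.
\end{proof}

\begin{corollary}
\label{CIRCLE}
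In polynomial time one can find a 3-colouring of a circle graph, or a
three-page book embedding of a graph with a prescribed vertex order,
whenever one exists.
\end{corollary}

\begin{proof}
Algorithm \ref{ALG} applies to any diagram, and a diagram representing
a given circle graph can be found in polynomial time \cite{Spi}. For
book embeddings, replace each vertex by a block of consecutive points,
one for each incident edge, ordered so that edges with a common vertex
do not cross. The admissible assignments of edges to pages are the
proper colourings of the resulting diagram.
\end{proof}

\section{Larger networks}

We rely here on the theorem of Unger \cite{Ung1} that, for each fixed
$k\ge4$, it is NP-complete to decide whether a circle graph is
$k$-colourable. The transfer of this result to mixed networks is
routine, and a similar transfer for graph layouts appears in
\cite{CKN}.

\begin{proposition}
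\label{HARD}
If $s+2d\ge4$, then deciding sortability is NP-complete.
\end{proposition}

\begin{proof}
The problem is in NP by Proposition \ref{LABEL}. Put $k=s+2d$ and let
$G$ be a diagram. Surround it by $q+d$ families, each consisting of
$k+1$ pairwise crossing chords. Do this so that every chord of each
family is inside every chord of the previous family, and every chord of
$G$ is inside all the new chords. Call the result $G'$.

In a valid labelling of $G'$, each family contains a chord with a
through label. These $q+d$ chords are nested, so by (V2) there is one
in every queue and every deque. By (V2) again, all the chords of $G$
are coloured, and so $G$ is properly $k$-colourable. Conversely, a
proper $k$-colouring of $G$ extends to a valid labelling of $G'$: send
each family from head to tail through its own queue or deque.

Now insert, immediately before each right end in $G'$, a {\em short}
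chord joining two new adjacent points. A short chord crosses nothing
and has nothing inside it, so it may be given any colour, and the
existence of a valid labelling is unaffected. Number all the chords in
order of their right ends, and read them in order of their left ends to
obtain a permutation $\pi$. After any left end, the next right end
belongs to a short chord which does not begin before that left end. So
no input takes place while the item due next is in storage. Our diagram
is therefore the diagram of $\pi$, apart from unused points, and $\pi$
is sortable if and only if $G$ is properly $k$-colourable.
\end{proof}

With $s=3$ and $q=d=0$, the same construction shows that sorting with
three stacks is equivalent to 3-colouring circle graphs. Combining the
proposition with Theorem \ref{MAIN}, we obtain:

\begin{theorem}
\label{DICH}
For fixed $s$ and $q$, sortability by $s$ stacks and $q$ queues in
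parallel is decidable in polynomial time if $s\le3$, and is NP-complete
otherwise. For fixed $s$ and $d$, sortability by $s$ stacks and $d$
deques in parallel is decidable in polynomial time if $s+2d\le3$, and
is NP-complete otherwise.
\end{theorem}

\section{Enumeration of sorting procedures}

We return to three stacks. The eager ways of sorting a permutation
correspond to the proper 3-colourings of its diagram, and we now count
these. Algorithm \ref{ALG} cannot be used as it stands, because it may
assemble the same colouring in many different ways. However, the
constructions of Section \ref{CUTSEC} involve no arbitrary choices, so
each colouring has a definite tree. We will enlarge the signatures
until they reveal whether a given partition is the one which that tree
uses.

\begin{theorem}
\label{COUNT}
The number of proper 3-colourings of a circle graph, and hence the
number of eager ways of sorting a permutation with three stacks in
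parallel, can be computed in polynomial time.
\end{theorem}

\begin{proof}
Let $\X$ be a family of at most three disjoint intervals, with union
$R$. By a cell of $\X$ we mean a cell of one of its members. The {\em
palette} of a colouring of $E[R]$ records, for each two distinct cells
of $\X$, the set of colours used on the chords joining them.

There are at most $6\ell$ cells. In a proper colouring, the pairs of
cells joined by a chord of a given colour form an outerplanar graph,
which has at most $12\ell$ edges. So if $E[R]$ has a proper colouring
at all, then at most $36\ell$ pairs of cells are joined by chords. In
that case there are at most $7^{36\ell}\le N^{102}$ possible palettes.

A {\em state} $S$ consists of families $\X$ and $\J$, a colouring
$\varphi$ of $\partial R$ for which $(\X,\J)$ is a good frame, and a
palette. Let $\Omega(S)$ be the set of proper colourings of $E[R]$
which extend $\varphi$ and have this palette. We have $|\J|\le144$, and
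if $\Omega(S)$ is non-empty then $\varphi\in\C(R)$, by the proof of
Lemma \ref{CAT}. So in polynomial time we can list a set of states
which includes all those with $\Omega(S)$ non-empty. The number we want
is the sum of $|\Omega(S)|$ over the states whose frame is
$(\{[N]\},\emptyset)$.

Let $S$ be a state with $|R|\ge4$, and let $g\in\Omega(S)$. The
construction in Proposition \ref{SPLIT}, applied to the diagram $E[R]$
coloured by $g$, gives two good frames $(\X_i,\J_i)$, with regions
$R_i$. Together with the restrictions of $g$ to $E[R_1]$ and $E[R_2]$,
these determine states $S_1$ and $S_2$. We say that $g$ {\em leads to}
$(S_1,S_2)$. We claim that, if some $g$ leads to $(S_1,S_2)$, then
restriction is a bijection from the set of all members of $\Omega(S)$
which lead to $(S_1,S_2)$ onto $\Omega(S_1)\times\Omega(S_2)$.

Restriction is injective because $E[R]=E[R_1]\cup E[R_2]$. To see that
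it is surjective, take $g_1\in\Omega(S_1)$ and $g_2\in\Omega(S_2)$.
They agree with $g$ on $\partial R_1$ and $\partial R_2$ respectively,
so they combine to give a colouring $g'$ of $E[R]$ extending $\varphi$.
This colouring is proper by two applications of the argument of Lemma
\ref{SWAP}, with cells in place of maximal intervals. The palette omits
the chords with both ends in a single cell of $\X_i$, but such a chord
cannot cross one which has no end in $R_i$.

The colourings $g$ and $g'$ use the same set of colours between any two
distinct cells of $\X_1\cup\X_2$. By Lemma \ref{CELLS}, every cell of
$\X$ is a union of such cells, so $g'\in\Omega(S)$. Now compare the
construction for $g'$ with that for $g$. The refinement to four
intervals depends only on $\X$, $\J$ and $\varphi$, so it is the same
for both. After that, each decision made for $g$ in Lemma \ref{CUT}
depends on whether two disjoint unions of its batches form a uniform
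pair. We saw that each cell of $\X_1\cup\X_2$ lies in a single batch,
so these sets are unions of cells. By induction on the steps, the same
decisions are made for $g'$. Thus $g'$ leads to $(S_1,S_2)$, and the
claim is proved.

It follows that
\[
|\Omega(S)|=\sum|\Omega(S_1)|\,|\Omega(S_2)|,
\]
where the sum is over the pairs to which some member of $\Omega(S)$
leads. We evaluate this recurrence in order of increasing $|R|$,
storing one member of each non-empty $\Omega(S)$, and treating the
states with $|R|\le3$ directly. By the claim, a pair $(S_1,S_2)$ occurs
in the sum exactly when the two stored members combine to give a member
of $\Omega(S)$ which leads to $(S_1,S_2)$. This can be tested in
polynomial time, and all the numbers involved are at most $3^n$.
\end{proof}

Among parallel networks of stacks, queues and deques, Theorem
\ref{MAIN} and Proposition \ref{HARD} leave undecided only those with
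one deque, at most one stack, and at least one queue. Theorem
\ref{TREE} still applies to them, but our proof of Lemma \ref{THROUGH}
does not, because items passing through the deque cannot be exchanged
freely with items in a queue. The first such case is:

\begin{question}
Can the permutations sortable by a deque and a queue in parallel be
recognised in polynomial time?
\end{question}

\end{document}
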